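\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}

\title{Linear drag keeps forced two-dimensional Euler flows Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The 2D Euler and Navier-Stokes equations with a force and a linear drag are a standard setting for two-dimensional turbulence. Bernard, and Nam, Ott, Antonsen and Guzdar, predicted that any positive drag leaves the velocity regular at small scales and steepens the $k^{-3}$ energy spectrum by a power. We prove this for every bounded H\"older continuous force. The velocity is Lipschitz and the vorticity is H\"older continuous, uniformly in time and, on the torus, in viscosity. Consequently, the attractor of the damped Euler equation consists of $C^{1,\alpha}$ flows, and the enstrophy dissipation vanishes as a power of viscosity. Stationary solutions of the damped Euler equation driven by white noise are also shown to be $C^{1,\alpha}$. The proof compares the modulus of continuity of vorticity with a solvable model of hyperbolic flow near a wall. A boundary layer in the disk shows that our Lipschitz constant and H\"older exponent are asymptotically exact.
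\end{abstract}
\maketitle

\section{Introduction}
How rough a two-dimensional flow becomes when it is stirred for a long time is a basic question in the theory of turbulence. In experiments, in geophysical models and in most simulations, the energy supplied by stirring is removed by friction against the bottom. This leads to the equation
\begin{equation}\label{eq}
\pa_t\omega+(u\cdot\na)\omega+\gamma\omega=\nu\Delta\omega+f,\qquad u=\na^\perp(-\Delta)^{-1}\omega,
\end{equation}
where $\na^\perp=(-\pa_{x_2},\pa_{x_1})$, $\gamma>0$ is the drag and $\nu\ge0$ is the viscosity. In this paper the domain $D$ is either the torus $\T^2$, where $\omega$ and $f$ have mean zero, or a smooth bounded simply connected domain, where $\Delta$ is the Dirichlet Laplacian. We allow $\nu>0$ only on the torus.

For flows without drag, Kraichnan \cite{Kr} predicted the energy spectrum $k^{-3}$, which leaves the vorticity with no positive regularity as $\nu\to0$. Bernard \cite{Be} and Nam, Ott, Antonsen and Guzdar \cite{NOAG} argued that any $\gamma>0$ changes this picture. The velocity should be regular, the small scales of vorticity should behave like a decaying passive scalar, and the spectrum should be $k^{-3-\xi}$ with $\xi>0$. Simulations support the prediction \cite{NOAG,BCMV}. The argument for it assumes that nearby particles separate at a bounded exponential rate, and this is the point that needs proof.

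The mathematical theory of \eqref{eq} rests on the $L^p$ bounds for vorticity. Steady weak solutions with $\nu=0$ were constructed in \cite{BCT,Sa}. Ilyin \cite{Il} obtained an attractor in a weak topology. Attraction in the strong $H^1$ and $W^{1,p}$ norms of velocity, $p<\infty$, was proved in \cite{CVZ,CIZ}. Bessaih and Ferrario \cite{BF} constructed invariant measures on bounded vorticities for white in time forcing. Constantin and Ramos \cite{CR}, working in the plane, confirmed one part of Bernard's prediction: the mean enstrophy dissipation tends to zero with $\nu$. Their compactness argument gives no rate. To the best of our knowledge, no Lipschitz bound on $u$ or H\"older bound on $\omega$ that is uniform in time and viscosity has been available, unless the drag is large compared with the force.

The obstacle is the logarithm in the Biot-Savart law. Bounded vorticity gives only a log-Lipschitz velocity, and the regularity that such a field propagates has an exponent tending to zero in time \cite{MP,BN}. The classical estimate for the gradient reads
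\[
\frac{d}{dt}\log\|\na\omega\|_\infty\le C\|\omega\|_\infty\log\|\na\omega\|_\infty-\gamma+\text{lower order terms}.
\]
Since the force keeps $\|\omega\|_\infty$ from decaying, the drag is lost in this inequality once the gradient is large, and the resulting bound is double exponential. For $\gamma=0$, Kiselev and \v Sver\'ak \cite{KS} showed that such growth does occur, near a hyperbolic point on the boundary of a disk. Zlato\v s \cite{Z} found its maximal rate, and Chen and Zhang \cite{CZ} recently gave an infinite energy example in the plane.

Our argument is related to the work of He and Kiselev \cite{HK} on models of hyperbolic flow near a wall. They follow a front of vorticity on a logarithmic scale and show that a depletion of its strength along the way can defeat the nonlocal feedback. They also compute the vorticity created by a source through a back-to-label map, and insert it into the main term of the Biot-Savart law to get a closed differential inequality. Similar steps appear in our analysis of the modulus of continuity of an arbitrary solution of \eqref{eq}. The depletion now comes from drag rather than from shear, and the resulting model is a rigorous majorant for the full equation.

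Let $d$ be the diameter of $D$, and let $[\,\cdot\,]_\alpha$ be the H\"older seminorm in space, so that $[u]_1$ is the Lipschitz constant of $u$. We assume that $f$ is continuous on $\overline D\times\R$ and that
\begin{equation}\label{force}
|f(x,t)|\le F,\qquad |f(x,t)-f(y,t)|\le F\Big(\frac{|x-y|}{\ell}\Big)^\beta
\end{equation}
for some $F>0$, $0<\beta\le1$ and $0<\ell\le d$. Set
\begin{equation}\label{Lambda}
G=\frac F{\gamma^2},\qquad L=\log\frac d\ell,\qquad
\Lambda=\gamma\Big(\frac2\pi GL+\frac{C_*}{\beta}(1+G)\sqrt{1+L}\Big)e^{2G/\pi},
\end{equation}
where $C_*\ge1$ is a sufficiently large constant depending only on $D$. We call a weak solution \emph{eternal} if $\omega\in L^\infty(D\times\R)$. Steady and time periodic solutions with bounded vorticity are examples.

\begin{thm}\label{T1}
Let $\gamma>0$, $\nu\ge0$, and assume \eqref{force}. Every eternal solution of \eqref{eq} satisfies, for all $t$ and all $0<\alpha<\gamma/\Lambda$,
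\begin{equation}\label{main}
[u(\cdot,t)]_1\le\Lambda,\qquad [\omega(\cdot,t)]_\alpha\le\frac{2F\ell^{-\alpha}}{\gamma-\alpha\Lambda}.
\end{equation}
For the solution with any initial data $\omega_0\in C^\beta(\overline D)$, both seminorms are bounded on $[0,\infty)$, and their upper limits as $t\to\infty$ satisfy \eqref{main}.
\end{thm}

\begin{cor}\label{C1}
Assume \eqref{force} and fix $0<\alpha<\gamma/\Lambda$.

a) Let $\nu=0$ and let $f$ be independent of time. The set $\mathcal A$ of values at $t=0$ of eternal solutions is bounded in $C^\alpha(\overline D)$ and compact in $L^\infty(D)$. It attracts bounded sets of $L^\infty(D)$ in the $L^\infty$ norm.

b) Let $D=\T^2$, $0\le\nu\le1$ and $\omega_0\in C^\beta$. With $C$ independent of $\nu$, $\omega_0$ and $N\ge1$,
\begin{equation}\label{spectrum}
\limsup_{t\to\infty}\sum_{|k|\ge N}|\hat u(k,t)|^2\le CN^{-2-2\alpha},
\end{equation}
and, if $\nu>0$,
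\begin{equation}\label{diss}
\limsup_{T\to\infty}\frac\nu T\int_0^T\|\na\omega\|_{L^2}^2\,dt\le C\nu^\alpha.
\end{equation}
\end{cor}

\begin{rmk}
1. The bound \eqref{spectrum} says that the energy spectrum, averaged over dyadic shells, is at most $Ck^{-3-2\alpha}$. We do not determine the slope for a typical turbulent flow, which may be much steeper.\\
2. A term $bu_2$, with $b$ constant, may be added to \eqref{eq}. When $\omega$ is bounded it is H\"older continuous and can be counted as part of the force. In particular, all solutions of the Stommel-Charney model \cite{BCT} in $D$ with bounded vorticity and H\"older force have $C^{1,\alpha}$ velocity for some $\alpha>0$.
\end{rmk}

The estimate behind Theorem \ref{T1} allows the size of the force to vary in time. It therefore applies to the random equation
\begin{equation}\label{sde}
d\omega+\big((u\cdot\na)\omega+\gamma\omega\big)dt=\sum_{k=1}^n\sigma_k(x)\,dW_k .
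\end{equation}
Here the $\sigma_k\in C^\infty(\overline D)$ are not all zero and have mean zero on the torus. The $W_k$ are independent two-sided Brownian motions with respect to a filtration to which $\omega$ is adapted.

\begin{thm}\label{T2}
Let $\gamma>0$ and let $\omega(t)$, $t\in\R$, be a stationary solution of \eqref{sde} with paths in $L^\infty_{loc}(\R;L^\infty(D))$. For every $1\le q<\infty$, the moment $\E[u(\cdot,t)]_1^q$ is bounded by a constant depending only on $q$, $\gamma$, $D$ and the $\sigma_k$. Almost surely there is $\alpha>0$, possibly random, such that $\omega(\cdot,t)\in C^\alpha(\overline D)$ for all $t$.
\end{thm}

The constant $\Lambda$ is exponentially large in $F/\gamma^2$. Our last result shows that this is a feature of the equation. Let $\chi$ be a smooth odd function with $0\le\chi'\le1$ and $\chi=1$ on $[2,\infty)$.

\begin{thm}\label{T3}
Let $D$ be the unit disk centered at $(0,1)$, let $\nu=0$, and let $f(x)=F\chi(x_1/\ell)$, so that \eqref{force} holds with $\beta=1$. Fix $F,\gamma>0$ and $0<\delta<1$. If $\ell$ is sufficiently small, then every eternal solution that is odd in $x_1$ satisfies, at all times,
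\[
[u(\cdot,t)]_1\ge(1-\delta)\Lambda,\qquad \omega(\cdot,t)\notin C^\alpha(\overline D)\quad\text{for }\alpha>\frac{\gamma}{(1-\delta)\Lambda}.
\]
Such solutions exist.
\end{thm}

Section 2 introduces the model and proves Theorem \ref{T1}, Corollary \ref{C1} and Theorem \ref{T2}. Section 3 is devoted to Theorem \ref{T3}.

\section{The One-Dimensional Model}
\subsection{Derivation and idea of the proof}
To treat \eqref{eq} and \eqref{sde} together, we consider
\begin{equation}\label{gen}
\pa_t\theta+(u\cdot\na)\theta+\gamma\theta=\nu\Delta\theta+g,\qquad u=\na^\perp(-\Delta)^{-1}\theta+v.
\end{equation}
Here $\theta$ is bounded on bounded time intervals, and $g$ is continuous and H\"older in $x$. The field $v$ is continuous, Lipschitz in $x$, divergence free and tangent to $\pa D$.

The velocity $u$ is log-Lipschitz, so it has a continuous area preserving flow. When $\nu=0$, bounded weak solutions are given by integration along this flow \cite{MP}. If $X_\tau$ is the trajectory with $X_t=x$, then for $s\le t$
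\begin{equation}\label{rep}
\theta(x,t)=e^{-\gamma(t-s)}\theta(X_s,s)+\int_s^te^{-\gamma(t-\tau)}g(X_\tau,\tau)\,d\tau .
\end{equation}
When $\nu>0$, the Feynman-Kac formula gives \eqref{rep} with an expectation on the right hand side, where
\[
X_\tau=x-\int_\tau^tu(X_r,r)\,dr+\sqrt{2\nu}\,\mathsf B_{t-\tau}
\]
and $\mathsf B$ is a planar Brownian motion. We always use the same $\mathsf B$ for different points $x$. The difference of two trajectories then satisfies $\frac{d}{d\tau}(X-Y)=u(X,\tau)-u(Y,\tau)$, exactly as for $\nu=0$. All estimates of separation below hold path by path, and we omit this expectation from the notation.

For an eternal solution of \eqref{eq} we can send $s\to-\infty$ and get
\begin{equation}\label{repinf}
\omega(x,t)=\int_{-\infty}^te^{-\gamma(t-\tau)}f(X_\tau,\tau)\,d\tau .
\end{equation}
In particular, $\omega$ is continuous and $|\omega|\le F/\gamma=\gamma G$.

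We measure distances by their \emph{depth} $z=\log(d/|x-y|)\ge0$, and define the \emph{profile}
\[
\mu(z,t)=\sup\big\{|\theta(x,t)-\theta(y,t)|:\ x,y\in\overline D,\ |x-y|\le de^{-z}\big\}.
\]
It is nonincreasing in $z$. Two particles at depth $z$ are strained by all larger scales, and we will see that the scales in $[z,z+dz]$ contribute at most $\mu\,dz/\pi$. Meanwhile, the difference of the values carried by the particles decays at rate $\gamma$. Below the scale of the force, the worst case should therefore be described by
\begin{equation}\label{model}
\pa_t\mu+S\,\pa_z\mu=-\gamma\mu,\qquad \pa_zS=\frac\mu\pi,\qquad z>L.
\end{equation}
The second relation is the Biot-Savart law of Choi, Kiselev and Yao \cite{CKY} for hyperbolic flow along a wall, written in the logarithmic variable. The propagation of a general modulus of continuity is familiar from \cite{KNV}, and the integral $\int\mu\,dz$ is the Dini norm used for the Euler equation in \cite{Ko}.

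Label each characteristic of \eqref{model} by the time $s$ at which it leaves $z=L$. Along it, $\mu$ decays like $e^{-\gamma(t-s)}$. Neighboring characteristics spread apart at rate $\mu/\pi$, so their distance grows by a factor of at most $\exp(\mu(L,s)/\pi\gamma)$ over all time. Hence $\int\mu\,dz$, rewritten as an integral over labels, converges exponentially. We now carry out this argument for the true profile.

\subsection{Comparison with the model}
We first need the Biot-Savart estimate with the exact constant in front of the logarithmic term. It is a version for general profiles of the bound in \cite[Section 2]{Z}.

\begin{lem}\label{LBS}
Let $\theta\in C(\overline D)$ have profile $\mu$, and let $u=\na^\perp(-\Delta)^{-1}\theta$. There is $C_D$ depending only on $D$ such that, for $|x-y|=de^{-z}$,
\[
|u(x)-u(y)|\le|x-y|\Big(C_D\|\theta\|_\infty+\frac1\pi\int_0^z\mu(\zeta)\,d\zeta\Big).
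\]
\end{lem}
\begin{proof}
Write $M=\|\theta\|_\infty$. Since $|u|\le CM$, we may assume that $|x-y|$ is small. We identify $\R^2$ with $\mathbb C$.

Consider first a vorticity $h$ in the upper half-plane $\R^2_+$ with $\|h\|_{L^1}+\|h\|_\infty\le CM$, and extend it as an odd function. The complex conjugate of its velocity $U$ equals $\frac1{2\pi}\int\frac{h(\xi)}{w-\xi}\,d\xi$, up to a constant factor of modulus one; here $d\xi$ is area measure. Let $r=|w-w'|<1/2$. In the formula for $U(w)-U(w')$, the regions $|\xi-w|<2r$ and $|\xi-w|>1$ contribute $O(Mr)$. In the remaining region we expand the kernel to first order, with an error that again contributes $O(Mr)$. Thus
\begin{equation}\label{half}
\frac{|U(w)-U(w')|}{r}\le CM+\frac1{2\pi}\bigg|\int_{r<|\xi-w|<1}\frac{h(\xi)}{(\xi-w)^2}\,d\xi\bigg|.
\end{equation}
Let $m(\rho)$ be the oscillation of $h$ on $\R^2_+\cap\{|\xi-w|\le2\rho\}$, and put $\rho_0=\min\{1,\max\{r,w_2\}\}$. For $r<\rho<\rho_0$, the circle of radius $\rho$ about $w$ lies in $\R^2_+$. Subtracting a constant from $h$, we get
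\[
\Big|\int_0^{2\pi}e^{-2i\phi}h(w+\rho e^{i\phi})\,d\phi\Big|\le\frac{m(\rho)}2\int_0^{2\pi}|\cos2\phi|\,d\phi=2m(\rho).
\]
In the part $\rho_0<|\xi-w|<1$ of \eqref{half}, we move the center of both the kernel and the annulus to the boundary point $w_1$. The center moves by at most $\rho_0$, so the error is $O(M)$. By oddness, the angular integral now has modulus
\[
2\Big|\int_0^\pi\sin2\phi\;h(w_1+\rho e^{i\phi})\,d\phi\Big|\le2m(\rho).
\]
We conclude that
\begin{equation}\label{half2}
|U(w)-U(w')|\le r\Big(CM+\frac1\pi\int_r^1m(\rho)\frac{d\rho}\rho\Big).
\end{equation}
On the torus, the kernel differs from the planar one by a smooth function near the diagonal. The same calculation, with full circles only, proves the lemma in that case.

If $D$ is a bounded domain, fix two conformal maps of $\R^2_+$ onto $D$ that send infinity to different boundary points. For one of them, which we call $\Phi$, we have $x=\Phi(w)$ and $y=\Phi(w')$ with $|w|,|w'|\le C$. The map $\Phi$ is smooth and bi-Lipschitz on bounded subsets of $\overline{\R^2_+}$, and $J=|\Phi'|^2$ is bounded and integrable. By conformal invariance of the Dirichlet problem,
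\begin{equation}\label{conf}
u\circ\Phi=\Phi'J^{-1}U,\qquad\text{where $U$ is the velocity of } h=J\cdot(\theta\circ\Phi).
\end{equation}
Since $|x-y|=|\Phi'(w)|\,r\,(1+O(r))$, while $|U|\le CM$ and $U$ is log-Lipschitz, we find
\[
\frac{|u(x)-u(y)|}{|x-y|}\le\frac{|U(w)-U(w')|}{J(w)\,r}+CM.
\]
Moreover, $m(\rho)\le J(w)\,\mu\big((\log\frac1\rho-C)_+\big)+CM\rho$ and $|z-\log\frac1r|\le C$. As $\mu\le2M$, bounded shifts of the argument change the integral of $\mu$ by $O(M)$. The lemma now follows from \eqref{half2}.
\end{proof}

Now let $\theta$ be a continuous solution of \eqref{gen} for $t\ge t_0$, or for all $t$, in which case we write $t_0=-\infty$. Suppose that
\[
|g(x,t)-g(y,t)|\le H(t)\Big(\frac{|x-y|}\ell\Big)^\beta,\qquad [v(\cdot,t)]_1\le V(t),
\]
with $H$ and $V$ continuous. Let $M(t)=\|\theta(\cdot,t)\|_\infty$, fix $0<\ep\le1$, and define
\begin{align}
A(t)&=\ep+\frac{2M(t)}{\pi\gamma},\label{A}\\
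B(t)&=\Big(C_D+\frac{2L}\pi\Big)M(t)+V(t)+\frac\gamma\beta+\frac{H(t)}{\pi\beta\gamma\ep},\label{B}\\
E(t,s)&=\exp\big(A(s)(1-e^{-\gamma(t-s)})\big),\nonumber\\
S(z,t)&=B(t)+\frac1\pi\int_L^{\max\{z,L\}}\mu(\zeta,t)\,d\zeta.\nonumber
\end{align}
The function $S$ is continuous, and Lipschitz in $z$ locally uniformly in $t$. By Lemma \ref{LBS},
\begin{equation}\label{strain}
|u(x,t)-u(y,t)|\le S(z,t)\,|x-y|\qquad\text{if }|x-y|=de^{-z}.
\end{equation}
For $z\ge L$ and $t\ge s\ge t_0$, let $Z(t;z,s)$ solve $\pa_tZ=S(Z,t)$, $Z(s;z,s)=z$.

\begin{lem}\label{Lchar}
For $z'\ge z\ge L$ and $t\ge s$,
\begin{gather}
\mu(Z(t;z,s),t)\le e^{-\gamma(t-s)}\big(\mu(z,s)+\pi\gamma\ep\,e^{-\beta(z-L)}\big)\le\pi\gamma A(s)e^{-\gamma(t-s)},\label{decay}\\
0\le Z(t;z',s)-Z(t;z,s)\le(z'-z)E(t,s).\label{spread}
\end{gather}
\end{lem}
\begin{proof}
Write $Z(\tau)=Z(\tau;z,s)$. Take distinct points with $|x-y|\le de^{-Z(t)}$, and let $X_\tau,Y_\tau$ be their backward trajectories. By \eqref{strain}, the depth $\zeta(\tau)=\log(d/|X_\tau-Y_\tau|)$ satisfies $\zeta'\le S(\zeta,\tau)$. If $\zeta(\tau)<Z(\tau)$ at some $\tau\in[s,t]$, the ODE comparison principle would give $\zeta(t)<Z(t)$, which is false. Hence $\zeta\ge Z$ on $[s,t]$, and \eqref{rep} yields
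\begin{equation}\label{duh}
|\theta(x,t)-\theta(y,t)|\le e^{-\gamma(t-s)}\mu(z,s)+\int_s^te^{-\gamma(t-\tau)}H(\tau)e^{-\beta(Z(\tau)-L)}\,d\tau.
\end{equation}
Since $S\ge B$, the last two terms in \eqref{B} give
\[
\beta(Z(\tau)-z)\ge\gamma(\tau-s)+\frac1{\pi\gamma\ep}\int_s^\tau H.
\]
The integral in \eqref{duh} is therefore at most
\[
e^{-\gamma(t-s)}e^{-\beta(z-L)}\int_s^tH(\tau)\exp\Big(-\frac1{\pi\gamma\ep}\int_s^\tau H\Big)d\tau\le\pi\gamma\ep\,e^{-\gamma(t-s)}e^{-\beta(z-L)}.
\]
Together with $\mu(z,s)\le2M(s)$, this proves \eqref{decay}.

Characteristics do not cross, so $Q(t)=Z(t;z',s)-Z(t;z,s)\ge0$. As $\mu$ is nonincreasing,
\[
Q'(t)=\frac1\pi\int_{Z(t;z,s)}^{Z(t;z',s)}\mu(\zeta,t)\,d\zeta\le\gamma A(s)e^{-\gamma(t-s)}Q(t).
\]
Integration gives \eqref{spread}.
\end{proof}

The next lemma is the main estimate of the paper.

\begin{lem}\label{Lmain}
For every $t\ge t_0$,
\begin{equation}\label{key}
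[u(\cdot,t)]_1\le B(t)+\int_{t_0}^t\gamma e^{-\gamma(t-s)}A(s)B(s)E(t,s)\,ds+R(t),
\end{equation}
where $R=0$ if $t_0=-\infty$, and otherwise
\[
R(t)=e^{A(t_0)-\gamma(t-t_0)}\Big(\frac1\pi\int_L^\infty\mu(z,t_0)\,dz+\frac{\gamma\ep}\beta\Big).
\]
\end{lem}
\begin{proof}
By \eqref{strain}, $[u(\cdot,t)]_1\le B(t)+\frac1\pi\int_L^\infty\mu(z,t)\,dz$. Let $\mathcal Z(s)=Z(t;L,s)$ be the current depth of the label $s$. For $s'<s$ we have $\mathcal Z(s')=Z(t;Z(s;L,s'),s)$, so \eqref{spread} gives
\[
0\le\mathcal Z(s')-\mathcal Z(s)\le\big(Z(s;L,s')-L\big)E(t,s).
\]
The first factor on the right is $O(s-s')$ locally uniformly, and equals $(B(s)+o(1))(s-s')$ as $s'\uparrow s$. Thus $\mathcal Z$ is monotone and locally Lipschitz, with $|\mathcal Z'(s)|\le B(s)E(t,s)$ almost everywhere. Changing variables and applying \eqref{decay}, we obtain for every finite $s_0\in[t_0,t]$
\[
\frac1\pi\int_L^{\mathcal Z(s_0)}\mu(z,t)\,dz\le\int_{s_0}^t\gamma e^{-\gamma(t-s)}A(s)B(s)E(t,s)\,ds.
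\]
If $t_0=-\infty$, we let $s_0\to-\infty$. Then $\mathcal Z(s_0)\to\infty$ because $S\ge\gamma/\beta$, and \eqref{key} follows. If $t_0$ is finite, we take $s_0=t_0$ and parametrize the remaining half-line $[\mathcal Z(t_0),\infty)$ by $z\mapsto Z(t;z,t_0)$, $z\ge L$. This map has Lipschitz constant at most $e^{A(t_0)}$ by \eqref{spread}. The first inequality in \eqref{decay} then bounds the contribution of the half-line by $R(t)$.
\end{proof}

\subsection{Bounded force}
\begin{proof}[Proof of Theorem \ref{T1}]
We use Lemma \ref{Lmain} with $\theta=\omega$, $v=0$, $H=F$ and $\ep=(1+L)^{-1/2}$. For an eternal solution $M\le\gamma G$, so
\[
A\le\bar A=\ep+\frac{2G}\pi,\qquad B\le\bar B=\gamma\Big(\frac2\pi GL+C_DG+\frac1\beta+\frac G{\pi\beta\ep}\Big).
\]
The integrand in \eqref{key} increases with $A$ and $B$. The substitution $p=1-e^{-\gamma(t-s)}$ gives
\[
[u(\cdot,t)]_1\le\bar B+\bar B\int_0^1\bar Ae^{\bar Ap}\,dp=\bar Be^{\bar A}.
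\]
Since $e^\ep\le1+2\ep$, this is at most $\Lambda$ if $C_*$ is large enough.

Backward trajectories now satisfy $|X_\tau-Y_\tau|\le e^{\Lambda(t-\tau)}|x-y|$. We have $\alpha<\gamma/\Lambda\le\beta$, so \eqref{force} implies $[f]_\alpha\le2F\ell^{-\alpha}$. By \eqref{repinf},
\[
[\omega(\cdot,t)]_\alpha\le2F\ell^{-\alpha}\int_{-\infty}^te^{-(\gamma-\alpha\Lambda)(t-\tau)}\,d\tau=\frac{2F\ell^{-\alpha}}{\gamma-\alpha\Lambda}.
\]

For the initial value problem we take $t_0=0$. By \eqref{rep}, $M(t)\le\gamma G+e^{-\gamma t}\|\omega_0\|_\infty$. Hence $A$ and $B$ are bounded, with upper limits at most $\bar A$ and $\bar B$. The term $R(t)$ is finite because $\omega_0\in C^\beta$, and it tends to zero. By \eqref{key} and dominated convergence, $[u]_1$ is bounded and its upper limit is at most $\Lambda$. Finally, \eqref{rep} gives
\[
[\omega(\cdot,t)]_\alpha\le[\omega_0]_\alpha\,e^{-\int_0^t(\gamma-\alpha[u]_1)}+2F\ell^{-\alpha}\int_0^te^{-\int_\tau^t(\gamma-\alpha[u]_1)}\,d\tau,
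\]
which implies the remaining claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
a) Take solutions $\omega_j$ with initial data bounded in $L^\infty$, and times $t_j\to\infty$. The velocities of $\omega_j(\cdot,t_j+t)$ are uniformly bounded and uniformly log-Lipschitz. Along a subsequence, their trajectories $X^j_\tau$ therefore converge to a limit $X_\tau$, locally uniformly in $(\tau,x,t)$. Apply \eqref{rep} with $s=-t_j$. The first term tends to zero in $L^\infty$, so $\omega_j(\cdot,t_j+t)$ converges in $L^\infty$, locally uniformly in $t$, to $\int_{-\infty}^te^{-\gamma(t-\tau)}f(X_\tau)\,d\tau$. The velocities then converge uniformly, and the limit is an eternal solution. This shows that $\mathcal A$ is nonempty and attracts bounded sets. The same argument, applied to a sequence of eternal solutions, shows that $\mathcal A$ is compact. The $C^\alpha$ bound is \eqref{main}.

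b) Let $\omega_r=\varphi_r*\omega$ be a standard mollification at scale $r\le1$. For all large $t$, Theorem \ref{T1} gives
\[
\|\omega-\omega_r\|_\infty\le Cr^\alpha,\qquad\|\na\omega_r\|_\infty\le Cr^{\alpha-1}.
\]
With $r=1/N$, these bounds imply $\sum_{|k|\ge N}|\hat\omega(k,t)|^2\le CN^{-2\alpha}$, and hence \eqref{spectrum}. Next, $\tilde\omega=\omega-\omega_r$ solves
\[
\pa_t\tilde\omega+(u\cdot\na)\tilde\omega+\gamma\tilde\omega-\nu\Delta\tilde\omega=f-f_r+\int\na\varphi_r(y)\cdot\big(u(x-y)-u(x)\big)\big(\omega(x-y)-\omega(x)\big)\,dy.
\]
By \eqref{force} and Theorem \ref{T1}, the right hand side is $O(r^\alpha)$ for large $t$. Multiplying by $\tilde\omega$ and integrating, we see that the long time average of $\nu\|\na\tilde\omega\|_{L^2}^2$ is at most $Cr^{2\alpha}$. Also $\nu\|\na\omega_r\|_{L^2}^2\le C\nu r^{2\alpha-2}$. The choice $r=\sqrt\nu$ gives \eqref{diss}.
\end{proof}

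\subsection{Random force}
The right hand side of \eqref{key} is exponential in $M$, so we need exponential moments of $M$ of a prescribed order. We obtain them from a Gaussian bound in $L^4$.

\begin{lem}\label{Lgauss}
In the setting of Theorem \ref{T2}, $\E\exp(c\|\omega(t)\|_{L^4}^2)\le C$, where $c,C>0$ depend only on $\gamma$, $D$ and the $\sigma_k$.
\end{lem}
\begin{proof}
Let $X_\tau(a)$ be the trajectory that starts from $a$ at time $s<t$. It is adapted, and
\[
\omega(X_t(a),t)=e^{-\gamma(t-s)}\omega(a,s)+N(a),\qquad N(a)=\sum_k\int_s^te^{-\gamma(t-\tau)}\sigma_k(X_\tau(a))\,dW_k(\tau).
\]
The quadratic variation of this integral is at most $\varsigma=\|\sum_k\sigma_k^2\|_\infty/(2\gamma)$. Hence $\E e^{pN(a)}\le e^{p^2\varsigma/2}$ for all real $p$, and so $\E e^{N(a)^2/(4\varsigma)}\le\sqrt2$. Let $\mathcal E_s$ be the event $e^{-2\gamma(t-s)}\|\omega(s)\|_\infty^2\le4\varsigma$. Since the flow preserves area,
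\[
\E\Big(\mathbf 1_{\mathcal E_s}\int_De^{\omega(x,t)^2/(8\varsigma)}\,dx\Big)\le\sqrt2\,e\,|D|.
\]
By stationarity, the probability of $\mathcal E_s$ tends to one as $s\to-\infty$, and Fatou's lemma removes the indicator. The lemma follows by expanding the exponentials in power series and bounding the $L^4$ norm by the $L^{2j}$ norm for $j\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $\lambda>0$ to be chosen, let
\[
\xi_k(t)=\int_{-\infty}^te^{-\lambda(t-s)}\,dW_k(s),\qquad\eta=\sum_k\xi_k\sigma_k.
\]
At each time, the $\xi_k$ are independent centered Gaussian variables with variance $1/(2\lambda)$. The function $\theta=\omega-\eta$ solves \eqref{gen} with $\nu=0$ and
\[
v=\na^\perp(-\Delta)^{-1}\eta,\qquad g=(\lambda-\gamma)\eta-(u\cdot\na)\eta.
\]
We take $\beta=1/2$, $\ell=d$ and $\ep=1$. Since $\|u\|_{C^{1/2}}\le C\|\omega\|_{L^4}$, we may use
\[
V=C_1|\xi|,\qquad H=C_1|\xi|\big(\lambda+\gamma+\|\omega\|_{L^4}\big),
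\]
with $C_1$ independent of $\lambda$ and so large that also $\|g\|_\infty\le H$.

Let $p=8q/(\pi\gamma^2)$, and let $c$ be as in Lemma \ref{Lgauss}. Then
\[
pH\le\frac c2\|\omega\|_{L^4}^2+\frac{p^2C_1^2}{2c}|\xi|^2+pC_1(\lambda+\gamma)|\xi|.
\]
Choose $\lambda>p^2C_1^2/c$. By the Cauchy-Schwarz inequality and Lemma \ref{Lgauss}, $\E e^{pH(t)}\le C$ for all $t$.

By stationarity, $e^{\gamma s}\|\theta(s)\|_\infty\to0$ in probability as $s\to-\infty$, and hence almost surely along a sequence. So \eqref{repinf} holds with $\theta,g$ in place of $\omega,f$. In particular, $\theta$ is continuous and $M(t)\le\int_{-\infty}^te^{-\gamma(t-s)}H(s)\,ds$. Jensen's inequality gives $\E e^{p\gamma M(t)}\le C$, that is, $\E e^{4qA(t)}\le C$. All moments of $B(t)$ are bounded as well. Since $A(s)E(t,s)\le e^{2A(s)}$, Lemma \ref{Lmain} and Minkowski's inequality yield
\[
\big\|[u(\cdot,t)]_1\big\|_{q}\le\|B(t)\|_q+\sup_s\|B(s)\|_{2q}\,\|e^{2A(s)}\|_{2q}\le C,
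\]
where the norms are taken over the probability space.

By Birkhoff's theorem, $\frac1T\int_{-T}^0[u]_1\,dt$ converges almost surely to a finite limit $\lambda_*$. Choose $0<\alpha\le1/2$ with $\alpha\lambda_*<\gamma/2$. The representation of $\theta$ gives, for every $t$,
\[
[\theta(\cdot,t)]_\alpha\le C\int_{-\infty}^tH(s)\,e^{-\int_s^t(\gamma-\alpha[u]_1)}\,ds.
\]
This is finite because $\int_{-\infty}^0e^{\gamma s/2}H(s)\,ds$ has finite expectation. As $\eta$ is smooth in $x$, the proof is complete.
\end{proof}

\section{A Boundary Layer That Attains the Bounds}
\subsection{The Setting}
We now take $D$ and $f$ as in Theorem \ref{T3}, and write $M=F/\gamma$. The solution with zero initial data is odd in $x_1$, by uniqueness. The proof of Corollary \ref{C1}(a) applied to it produces an odd eternal solution.

Let $\omega$ be any odd eternal solution. Its flow preserves the half-disk $D^+=D\cap\{x_1>0\}$ and fixes the origin. On $D^+$ we have $0\le f\le F$, and $f=F$ outside a strip of area at most $4\ell$. Hence \eqref{repinf} and the conservation of area give
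\begin{equation}\label{mass}
0\le\omega\le M\ \text{ in }D^+,\qquad\int_{D^+}(M-\omega)\,dx\le4M\ell.
\end{equation}

We flatten the boundary by the conformal map
\[
x=\Phi(w)=\frac{w}{1-iw/2},\qquad J(w)=|\Phi'(w)|^2=|1-iw/2|^{-4}\le1.
\]
It maps $\R^2_+$ onto $D$, commutes with the reflection across the vertical axis, and satisfies $x_1=w_1\sqrt J$. From now on we regard $\omega$ and $f$ as functions of $w$. By \eqref{conf}, particles move according to $\dot w=U/J$, where $U$ is the half-plane velocity of $J\omega$. Define
\[
\Omega(r,t)=\frac4\pi\int_{y_1,y_2>0,\ |y|>r}\frac{y_1y_2}{|y|^4}J(y)\,\omega(y,t)\,dy,
\]
which is nonincreasing in $r$. We use the lemma of Kiselev and \v Sver\'ak \cite{KS} in the form given in \cite[Lemma 2.1]{Z}. It applies to any bounded integrable vorticity on the half-plane that is odd in the first variable. In our notation it states that, in the first quadrant,
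\begin{equation}\label{KS}
U_j(w,t)=(-1)^j\big(\Omega(|w|,t)+b_j(w,t)\big)w_j,\qquad|b_j|\le C_0M\Big(1+\log\frac{w_1+w_2}{w_j}\Big),
\end{equation}
for $j=1,2$, with a universal constant $C_0$.

\subsection{Preliminary Calculations}
Fix $K\ge2$, and set $\vartheta=1-1/K$ and $b_*=C_0M(1+\log(1+K))$. The constants below may depend on $K$, $F$ and $\gamma$, but not on $\ell$ or on the solution.

Let $I(r)$ be the integral defining $\Omega(r,t)$ with $\omega$ replaced by $1$. Then $I(r)=\frac2\pi\log\frac1r+O(1)$ for $r\le1$. By \eqref{mass},
\begin{equation}\label{Om}
MI(r)-4M\ell r^{-2}\le\Omega(r,t)\le MI(r).
\end{equation}
Choose $r_1\le1$ so that $J\ge\vartheta$ for $|w|\le r_1$ and $MI(r_1)\ge Kb_*+M$. If $\ell\le r_1^2/4$, then
\begin{equation}\label{seed}
\Omega(r,t)\ge Kb_*\qquad\text{for all }r\le r_1,\ t\in\R.
\end{equation}
We work in the triangle
\[
\Gamma=\{0<w_1\le r_2,\ 0\le w_2\le Kw_1\},\qquad r_2=\frac{r_1}{2K},
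\]
and give a point of $\Gamma$ the depth $z=\log(r_2/w_1)$. Note that $|w|\le r_1e^{-z}$ in $\Gamma$. Since $x_1\ge w_1/2$ there, we have $f=F$ at all points of $\Gamma$ with
\[
z\le z_*:=\log\frac{r_2}{4\ell}=L+O(1).
\]
Finally, define
\[
\Sigma(z)=\vartheta\inf_{t\in\R}\Omega(r_1e^{-z},t),\qquad T(z)=\int_{z_*}^{\max\{z,z_*\}}\frac{d\zeta}{\Sigma(\zeta)}.
\]
The function $\Sigma$ is positive and nondecreasing. We will see that $T(z)$ bounds the time since a particle at depth $z$ last felt the full force.

\begin{lem}\label{Llow}
There is $z_0$, independent of $\ell$, such that for all small $\ell$ and all $t$,
\[
\omega(w,t)\ge\vartheta Me^{-\gamma T(z)}\qquad\text{at every }w\in\Gamma\text{ of depth }z\ge z_0.
\]
\end{lem}
\begin{proof}
In $\Gamma$ we have $|b_1|\le b_*$, and on the side $w_2=Kw_1$ also $|b_2|\le b_*$. On that side, \eqref{KS} and \eqref{seed} give
\[
\frac d{dt}\log\frac{w_2}{w_1}=\frac{2\Omega+b_1+b_2}{J}>0.
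\]
The wall $w_2=0$ is invariant. Throughout $\Gamma$, the depth of a particle obeys $\dot z=(\Omega(|w|,t)+b_1)/J$, so by \eqref{Om} and \eqref{seed}
\begin{equation}\label{speed}
\Sigma(z)\le\dot z\le C_2(1+z).
\end{equation}
It follows that a trajectory traced backward from a point of $\Gamma$ stays in $\Gamma$, with decreasing depth, until it reaches $z=0$.

Choose $z_0$ so that $C_2^{-1}\log(1+z_0)=\gamma^{-1}\log K$, and take $\ell$ so small that $z_*\ge z_0$. Consider a particle at depth $z\ge z_0$ at time $t$. By the lower bound in \eqref{speed}, it was at depth $\min\{z,z_*\}$ at some time $t-s$ with $0\le s\le T(z)$. By the upper bound, it spent the preceding time interval of length $\gamma^{-1}\log K$ in $\Gamma\cap\{z\le z_*\}$, where $f=F$. At all other times $f\ge0$ along the trajectory. Thus \eqref{repinf} gives
\[
\omega(w,t)\ge F\int_s^{s+\gamma^{-1}\log K}e^{-\gamma\tau}\,d\tau=\vartheta Me^{-\gamma s}\ge\vartheta Me^{-\gamma T(z)}.\qedhere
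\]
\end{proof}

\subsection{The lower bound}
We now insert Lemma \ref{Llow} into the main term of the Biot-Savart law. This gives a differential inequality that matches Section 2 from below.

\begin{proof}[Proof of Theorem \ref{T3}]
Put $h=\log(2K)$ and $z_1=z_0+h$, and take $\ell$ so small that $z_*>z_1$. Let $z\ge z_1$. The points $y\in\Gamma$ with depth between $z_0$ and $z-h$ satisfy $|y|\ge r_1e^{-z}$. Moreover,
\[
\int_0^{Ky_1}\frac{y_1y_2}{|y|^4}\,dy_2=\frac{K^2}{1+K^2}\cdot\frac1{2y_1}\ge\frac\vartheta{2y_1}.
\]
Using Lemma \ref{Llow}, the bound $J\ge\vartheta$ in $\Gamma$, and the monotonicity of $T$, we obtain
\[
\Sigma(z)\ge a\int_{z_0}^{z-h}e^{-\gamma T(\zeta)}\,d\zeta\ge a\int_{z_1}^{z}e^{-\gamma T(\zeta)}\,d\zeta=:P(z),\qquad a=\frac2\pi\vartheta^4M.
\]
For almost every $z>z_*$ we have $T'=1/\Sigma\le1/P$, and therefore
\[
(\log P)'=\frac{ae^{-\gamma T}}{P}\ge ae^{-\gamma T}\,T'.
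\]
Since $T=0$ on $[z_1,z_*]$, integration gives
\[
P(z)\ge a(z_*-z_1)\exp\Big(\frac a\gamma\big(1-e^{-\gamma T(z)}\big)\Big).
\]
If $T$ is bounded, then $P(\infty)=\infty$ by the definition of $P$. Otherwise we pass to the limit in the last inequality. In both cases
\[
P(\infty)\ge a(z_*-z_1)e^{a/\gamma}=\frac2\pi\vartheta^4\gamma G\,\big(L+O(1)\big)\,e^{2\vartheta^4G/\pi}.
\]
By \eqref{Lambda}, $\Lambda/L\to\frac2\pi\gamma Ge^{2G/\pi}$ as $\ell\to0$. Choosing first $K$ large and then $\ell$ small, we get $P(\infty)\ge(1-\delta)\Lambda$.

It remains to approach the origin along the wall. There $|\dot w|\ge P(z)|w|$ by \eqref{speed}, while $\Phi'(0)=1$ and $u(0,t)=0$. Hence $[u(\cdot,t)]_1\ge P(\infty)\ge(1-\delta)\Lambda$. Furthermore,
\[
\limsup_{z\to\infty}\frac{T(z)}z\le\frac1{(1-\delta)\Lambda}.
\]
So if $\alpha>\gamma/((1-\delta)\Lambda)$, Lemma \ref{Llow} shows that $\omega(w,t)/|w|^\alpha\to\infty$ as $w\to0$ along the wall in $\Gamma$. Since $\omega$ vanishes on the vertical axis, it does not belong to $C^\alpha(\overline D)$.
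\end{proof}

\end{document}
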